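# Transversely Holomorphic Foliations of Closed Four-Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $M$ be a closed, oriented, smooth four-manifold and let $a,b\in H^2(M;\mathbb Z)$. We show that $a$ and $b$ are the tangent and normal Euler classes of a transversely holomorphic foliation of $M$ by surfaces if and only if they are the Euler classes of a splitting of $TM$ and satisfy Bott's condition $b^2=0$. This determines which closed, oriented four-manifolds carry such foliations, and hence which carry generalised complex structures of odd type. A simply connected one does so exactly when $b^+$ and $b^-$ are both odd.

**Key Words:** transversely holomorphic foliations, four-manifolds, torus surgery, loxodromic holonomy, generalised complex structures

**AMS Subject Classification:** 57R30 (37F75, 57K40, 53D18)

## 1 - Introduction.

In this paper, we solve the existence problem for transversely holomorphic foliations of closed, oriented four-manifolds.

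Let $M$ be a closed, connected, oriented, smooth four-manifold, with Euler characteristic $\chi$ and signature $\sigma$.

**Definition 1.1**

*A **transversely holomorphic foliation** $\mathcal F$ of a four-manifold is given by an open cover $(U_i)$ and smooth submersions $f_i:U_i\to\mathbb C$ which differ locally by biholomorphisms.*

The normal bundle $N\mathcal F$ is a complex line bundle, so the tangent bundle $T\mathcal F$ is oriented as well. We write $a(\mathcal F)=e(T\mathcal F)$ and $b(\mathcal F)=e(N\mathcal F)$.

In dimension three, the corresponding objects are rare. Brunella [3] and Ghys [10] classified them, and their list gives:

**Theorem 1.2 [Brunella, Ghys, 1996]**

*A closed, connected, oriented three-manifold which carries a transversely holomorphic flow is a Seifert manifold or a torus bundle over the circle.*

In dimension four, examples come from complex surfaces, fibrations, suspensions and products (see [5], [11]). To our knowledge, no general existence theorem was available. Thurston [18] showed that every plane field on a four-manifold is homotopic to a smooth foliation, but his method relies on compactly supported holonomy, which has no holomorphic counterpart. Indeed, a single compact leaf with finite holonomy forces every leaf of a transversely holomorphic foliation of $M$ to be compact [4].

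Our main result is that characteristic classes are nonetheless the only obstruction:

**Theorem 1.3**

*Let $a,b\in H^2(M;\mathbb Z)$. There exists a transversely holomorphic foliation $\mathcal F$ of $M$ with $a(\mathcal F)=a$ and $b(\mathcal F)=b$ if and only if*
$$a+b\equiv w_2(M)\ \mathrm{mod}\ 2,\qquad a^2=3\sigma,\qquad a\cdot b=\chi,\qquad b^2=0.\tag{1.1}$$

There is no hypothesis on the fundamental group or on the smooth structure. We prescribe the two Euler classes, but not the homotopy class of the plane field. Solving (1.1) gives:

**Corollary 1.4**

*$M$ carries a transversely holomorphic foliation if and only if:*

*(i) $\chi+\sigma$ and $\chi-\sigma$ are multiples of $4$, and*

*(ii) either $\chi=0$ or the intersection form is indefinite.*

*When $M$ is simply connected, this holds if and only if $b^+$ and $b^-$ are both odd.*

For example, every smooth manifold homeomorphic to the K3 surface carries such a foliation.

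Chen and Nie [5] proved that a closed, orientable four-manifold has a generalised complex structure of odd type (twisting by a closed three-form being allowed) if and only if it has a transversely holomorphic foliation. Hence:

**Corollary 1.5**

*$M$ carries a generalised complex structure of odd type if and only if it satisfies (i) and (ii).*

The proof starts from the observation that these foliations extend across surgeries along transverse tori. Torus surgeries connect any $M$ to a standard manifold, as in the work of Iwase [14] and of Baykur and Sunukjian [1]. The difficulty is to make the tori transverse.

We first confine their tangencies to small pleats, in the manner of Eliashberg and Mishachev [7]. We then slit each pleat and reglue the two lips through a loxodromic transformation. This is a form of grafting. As in the construction of projective structures by Gallo, Kapovich and Marden [9], it is controlled in the quotient torus of that transformation. The slit leaves two punctures, which we fill by surgery, and three further surgeries restore the ambient manifold. The use of foliated surgery to prove an existence theorem follows the work of Meigniez [17] in codimension one.

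The second section describes the surgeries. The third constructs foliations with a large supply of holonomy on standard manifolds. The fourth puts the tori into normal form, and the fifth makes them transverse. The sixth proves Theorem 1.3 and Corollary 1.4.

## 2 - Surgery.

### 2.1 Introduction.

From now on, everything is smooth, corners are rounded without comment, four-manifolds are oriented, and foliations are as in Definition 1.1. A simple loop in a leaf is **hyperbolic** when its multiplier, that is, the derivative of its holonomy, has modulus different from $1$. A pair of integers $(\chi,\sigma)$ is **admissible** when $\chi\pm\sigma$ are multiples of $4$. In this section we prove:

**Proposition 2.1**

*(1) The Euler classes of a foliation of a closed four-manifold satisfy (1.1), and (1.1) implies that $(\chi,\sigma)$ is admissible.*

*(2) Every admissible pair is realised by a closed, connected, foliated manifold $X_{\chi,\sigma}$. It may be chosen to contain a hyperbolic loop of multiplier $1/2$ which does not separate its leaf, and every neighbourhood of which meets every leaf.*

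The second part of this section fixes terminology. The third and fourth describe two kinds of surgery, and the fifth proves the proposition.

### 2.2 Transversals, Lanes and Hyperbolic Loops.

A **transversal** is an embedded surface transverse to the leaves. It inherits a complex structure. A framed closed transversal $C$ has a neighbourhood $C\times D^2$ foliated by the discs $\{p\}\times D^2$. We may therefore form fibre sums of foliations along biholomorphic framed transversals.

A **box** is an embedded product of a rectangle with a compact subset $P$ of a Riemann surface, on which the foliation is given by projection to $P$. We call $P$ the **footprint**, and always assume that the product structure extends to a neighbourhood of it. A **lane** is a box whose rectangle is regarded as a thin band joining two ends. Pushing a disc of a surface along a lane produces a **finger**.

A **wall** is an embedded surface $c\times[0,1]$, where $c$ is a curve transverse to the leaves and each segment $\{p\}\times[0,1]$ lies in a leaf. Suppose that a wall joins two transversals which lie, after transport by holonomy, on opposite sides of $c$. Near the wall, their union is a graph with a jump along $c$. Replacing the jump by a steep slope makes the union transversal. We do this without further mention.

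By Koenigs' linearisation theorem, a hyperbolic loop has a neighbourhood isomorphic to a neighbourhood of $\{w=0,s=0\}$ in
$$(\mathbb C\times\mathbb R\times[-1,1])\big/\big((w,t,s)\sim(e^{-\tau}w,t+1,s)\big),\qquad \operatorname{Re}\tau>0,\tag{2.1}$$
foliated by the level sets of $w$. Put
$$u=\log w,\qquad \rho=\operatorname{Re}u+t\operatorname{Re}\tau,\qquad m=2\pi i,\qquad E=\mathbb C/(\mathbb Zm+\mathbb Z\tau).$$
The coordinates $(u,\rho,s)$ identify $\{w\neq0\}$ with the product foliation of $E\times\mathbb R\times[-1,1]$. We call $E\times\{(\rho_0,s_0)\}$ a **Hopf torus**. It bounds the solid torus $\{\rho\leq\rho_0,\ s=s_0\}$, whose meridian is $m$. The sets $\{e^{2\rho}+s^2\leq\epsilon^2\}\cong S^1\times D^3$ are the **tubes** about the loop.

Finally, let $\Gamma$ be a compact, oriented surface without closed components, carrying a flat $\mathbb{CP}^1$-bundle with Möbius holonomy. Double each component. Then take the connected sum, inside the mirror halves, of these doubles and of finitely many tori with holonomies of the form $(g,\mathrm{Id})$. We obtain a flat bundle over a closed surface $\hat\Gamma$, with $\hat\Gamma\setminus\Gamma$ connected.

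We choose the tori so that the holonomy over $\hat\Gamma\setminus\Gamma$ is dense in $\mathrm{PSL}(2,\mathbb C)$, and so that $g(w)=w/2$ on two of them. The total space, with its horizontal foliation, will be called a **completion**. It has signature $0$ and dense leaves. Over $\hat\Gamma\setminus\Gamma$ it contains two disjoint hyperbolic loops of multiplier $1/2$ which do not separate their leaves.

### 2.3 Surgery Along Tori.

Let $T\times D^2$ be a framed torus in a four-manifold $X$, let $\mu=\{p\}\times\partial D^2$, and let $\lambda$ be an essential simple curve in $T$. We define $X(T,\lambda)$ by replacing $T\times D^2$ with $D^2\times T^2$, so that $\partial D^2$ is attached along the push-off of $\lambda$. The discs $D^2\times\{q\}$ are the **caps**, and $\{0\}\times T^2$ is the **core torus**. A surgery of the same kind along the core torus recovers $X$.

**Lemma 2.2**

*If $T$ is a transversal, then the foliation of $X\setminus(T\times D^2)$ extends to $X(T,\lambda)$. The caps are transversals bounded by the geodesics of $T$ parallel to $\lambda$, and we may choose on which side of these geodesics they lie.*

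**Proof:** Write $T=\mathbb C/\Lambda$, with coordinate $u$ and $\lambda\in\Lambda$. The function $w=\exp(\pm2\pi iu/\lambda)$ identifies $T$ with a Hopf torus of (2.1) whose meridian is $\pm\lambda$. The corresponding solid torus $V$ carries a flow transverse to its boundary. Glue in $V\times S^1$, foliated by the products of the orbits with $S^1=\mu$. The choice of sign determines the side. $\square$

We also need the usual description of round handles (see [1]). Surgery on a loop replaces $S^1\times D^3$ by $D^2\times S^2$, and surgery on a sphere does the reverse.

**Lemma 2.3**

*(1) $X(T,\lambda)$ is obtained by surgery on the loop $\lambda$, followed by surgery on the sphere produced by compressing $T$ along $\lambda$.*

*(2) Let $V$ be an embedded solid torus with longitude $\lambda$. Let $S$ be a sphere with trivial normal bundle meeting $V$ exactly in a disc of $\partial V\setminus\lambda$. Frame $T=\partial V\#S$ so that $\lambda$ is pushed off along $V$. Then $X(T,\lambda)$ is obtained by surgery on the core of $V$ and on $S$. The identification is the identity outside any given neighbourhood of $V\cup S$.*

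*(3) If instead $T=\partial V$, then $X(T,\lambda)$ is obtained by surgery on the core of $V$ and connected sum with $S^1\times S^3$.*

**Proof:** The trace of the surgery is a round handle $S^1\times D^2\times D^2$. Cutting $S^1$ into two arcs divides it into a $2$-handle and a $3$-handle, which proves (1). In (2), $\lambda$ is isotopic to the core of $V$, and after the first surgery the compression of $\partial V$ bounds a ball. The compression of $T$ is thus isotopic to $S$. Taking $S$ to be small and unknotted gives (3). $\square$

### 2.4 Sums Along Loops.

Given two disjoint hyperbolic loops with the same multiplier, remove a tube about each. Glue the boundaries by $(w,t,s)\mapsto(w,t,\pm s)$, with the sign dictated by the orientations. The leaves are transverse to these boundaries, so the result is foliated. We call it the **sum** along the two loops. The Euler characteristic and the signature are additive under this operation.

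We shall use modifications of a foliation with the following property:

$(*)$ Every new leaf meets the unmodified part, and two points of that part which lay on one leaf still do so.

**Lemma 2.4**

*Let $\gamma'\subset X'$ be a hyperbolic loop which does not separate its leaf, and whose tubes meet every leaf of $X'$. Then summing a possibly open foliated manifold $X$ with $X'$ along $\gamma'$ has property $(*)$, as a modification of $X$.*

**Proof:** Each local leaf $\{w=\text{constant}\neq0\}$ meets a tube in a half-plane. The boundary of this half-plane is connected, so a path in the leaf may be diverted around it. The local leaf $\{w=0\}$ meets the tube in an annulus, whose two boundary circles are joined in the sum through the leaf of $\gamma'$. Finally, every leaf of the complement of the tube in $X'$ reaches the boundary of that tube. $\square$

**Lemma 2.5**

*Let $\gamma\subset X$ be a hyperbolic loop. There is a modification with property $(*)$, supported in any given neighbourhood of $\gamma$, whose topological effect is a surgery on $\gamma$ and a connected sum with $S^1\times S^3$.*

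**Proof:** Foliate the Hopf surface
$$H=(\mathbb C^2\setminus0)/\langle\operatorname{diag}(e^\omega,\alpha)\rangle\cong S^1\times S^3$$
by the vector field $\nu z_1\partial_1+z_2\partial_2$, where $\nu\notin\mathbb R$. The torus leaf $\{z_1=0\}$ contains the loop $\kappa_1=\{|z_2|=1\}$, which is null-homotopic in $H$ and has multiplier $e^{2\pi i\nu}$. The torus leaf $\{z_2=0\}$ contains the loop $\kappa_2(t)=(e^{\omega t},0)$, which generates $\pi_1(H)$ and has multiplier $e^{\omega/\nu}/\alpha$. Every other leaf accumulates on $\kappa_1$.

Both multipliers can be made equal to that of $\gamma$. First choose $\nu$, then choose $\omega$ with $\operatorname{Re}\omega$ and $\operatorname{Re}(\omega/\nu)$ very negative, and then solve for $\alpha$, which satisfies $|\alpha|<1$.

Sum $X$ with $H$ along a parallel copy of $\gamma$ and $\kappa_2$. This replaces one copy of $S^1\times D^3$ by another, and so does not change $X$. Now sum along $\gamma$ and $\kappa_1$. Since $\kappa_1$ is null-homotopic, removing its tube amounts to a connected sum with $D^2\times S^2$. The topological effect is therefore as stated. Property $(*)$ follows as in Lemma 2.4, since neither $\kappa_i$ separates its leaf. $\square$

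### 2.5 Characteristic Numbers.

**Proof of Proposition 2.1:** (1) The splitting $TM=T\mathcal F\oplus N\mathcal F$ gives $w_2=a+b$, $\chi=a\cdot b$ and $3\sigma=a^2+b^2$. By Bott's argument [2], $N\mathcal F$ has a connection whose curvature is locally divisible by $df_i$, so that $b^2=0$.

If (1.1) holds, then $b\pm a$ are characteristic classes of the intersection form. Their squares $3\sigma\pm2\chi$ are thus congruent to $\sigma$ modulo $8$, which is admissibility.

(2) We use three blocks. Each is foliated by the fibres of a map to a one-dimensional complex orbifold. Each has a framed closed transversal which meets every leaf and whose components have genus at least $2$.

The first block is the product of a base of genus $2$ with a fibre of arbitrary genus $f$.

The second is a surface bundle of signature $4$ with a section of square zero. Bundles of signature $4$ exist for every fibre genus at least $3$ [8]. For large fibre genus, every class in the second homology of the mapping class group comes from the mapping class group fixing a disc [13]. This provides a bundle with such a section.

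For the third, take a free, orientation-preserving involution $\iota$ of a surface $F$ of genus $3$, and four parametrised discs which it permutes as $(12)(34)$. The group of mapping classes permuting these parametrised discs is an extension of $S_4$ by the mapping class group of a four-holed surface of genus $3$. The latter is perfect [16], and $(12)(34)\in A_4$. Hence $\iota$ is a product of $h$ commutators in this group, for some $h\geq2$.

Close up the resulting bundle over a one-holed surface of genus $h$ with $(F\times D^2)/(\iota,-1)$. The centres of the four discs form the required transversal. This block has Euler characteristic $8h-6$, so by (1) its signature is congruent to $2$ modulo $4$.

Reversing the orientation of the leaves changes the sign of the signature. We may thus choose finitely many blocks, including one of the first kind, with total signature $\sigma$. By Koebe's retrosection theorem, each component $C_j$ of their transversals is the quotient $\Omega_j/G_j$ of the domain of discontinuity of a Schottky group.

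Let $\Gamma_j$ be a compact, oriented surface with fundamental group $G_j$, carrying the tautological flat bundle. The graph of an equivariant map $\Omega_j\to\tilde\Gamma_j$ descends to a transversal biholomorphic to $C_j$. Its normal bundle is pulled back from $T\Gamma_j$ and is therefore trivial. Take a completion over the union of the $\Gamma_j$, and form its fibre sums with the blocks.

The result has signature $\sigma$ and contains the required loop. By (1), its Euler characteristic is congruent to $\chi$ modulo $4$. Increasing $f$ by one raises it by $4$, and adding a torus to $\hat\Gamma$ lowers it by $4$. We may thus make it equal to $\chi$. $\square$

## 3 - Reservoirs.

### 3.1 Introduction.

We shall need to use holonomy an unbounded number of times inside a fixed, topologically small region. We now define that region.

Let $D_r=\{|\zeta|\leq r\}$. Choose $\alpha_1,\alpha_2,\alpha_3$ of modulus less than $1/100$ which generate a dense subgroup of $\mathbb C$, with $\operatorname{Re}\alpha_1<0$. Define the loxodromic transformation $\delta$, with fixed points $\zeta=\pm1$, by
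$$w\mapsto e^{-\tau}w,\qquad w=\frac{1+\zeta}{1-\zeta},\qquad\tau=1+\frac{i\pi}2.\tag{3.1}$$
It maps the circular arc $A^+=\{\arg w=\pi/4\}$ onto $A^-=\{\arg w=-\pi/4\}$. Let $P_\delta$ be a disc neighbourhood of the region between $[-1,1]$ and $A^+$, so small that $P_\delta\cup\delta(P_\delta)\subset D_2$.

Let $Z$ be a one-holed torus. A **reservoir** $K$ is obtained from $D_{2000}\times Z$ by attaching lanes, called **handles**, orientably along disjoint arcs of $\partial Z$. Their holonomies are:

(a) $\zeta\mapsto\zeta+\alpha_j$ and $\zeta\mapsto e^{\alpha_j}\zeta$, with footprint $D_{50}$;

(b) $\delta$, with footprint $P_\delta$;

(c) $g_\pm(\zeta)=\zeta/2\pm500$, with footprint $D_{2000}$.

Topologically, $K$ is a ball with $1$-handles. Its **entrance** is the product of the interior of $D_{10}$ with a further arc of $\partial Z$. A reservoir in $X$ is **accessible** if every leaf of $X\setminus K$ contains a path ending at the entrance.

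**Proposition 3.1**

*Let $(\chi,\sigma)$ be admissible. For every sufficiently large $k$, there is a closed foliated manifold $X$ with these invariants such that:*

*(i) $X\cong N_k\#k(S^1\times S^3)$, where $N_k$ is simply connected and $N_{k+1}\cong N_k\#(S^2\times S^2)$;*

*(ii) the map $(a,b):H_2(X)\to\mathbb Z^2$ is onto;*

*(iii) $X$ contains an accessible reservoir lying in the interior of a ball.*

The second part of this section shows what a reservoir contains, and the third proves the proposition.

### 3.2 Networks.

A **word** is a composition of maps of types (a) and (b) and of their inverses, each applied within the domain of the corresponding handle. A **network** is an oriented finite union of boxes, with footprints in $D_{10}$, joined along disjoint arcs of their sides by lanes whose holonomies are words. Lanes may have free ends, over the interior of $D_{10}$.

**Lemma 3.2**

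*(1) An affine map between two round discs in $D_{10}$ is a uniform limit of affine words.*

*(2) Every network embeds in $K$, with its free ends on any prescribed disjoint arcs of the entrance.*

**Proof:** (1) Translate the first disc to the origin, rescale it, and translate again. In each step, approximate the translation vector, or the logarithm of the scale factor, by an integer combination of the $\alpha_j$. Order the terms so that the partial sums stay within $\sum|\alpha_j|$ of a straight segment. The intermediate discs then remain well inside $D_{50}$.

(2) Pass each lane through the handles named by its letters, using parallel strips for repeated letters. It remains to embed a ribbon graph whose ends lie on prescribed disjoint arcs of $\partial Z$, and whose pieces have footprints in $D_{100}$.

The discs $g_+^j(D_{100})$, for $j\geq0$, are pairwise disjoint. So, for every $n$, $K$ contains a product $D_{100}\times Z_n$, where $Z_n$ is a chain of $n$ copies of $Z$ joined through the handle $g_+$. This surface has genus $n$ and connected boundary, and it carries the prescribed arcs.

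The union of our ribbon graph with a collar of that boundary is a compact, oriented surface. Attaching a suitable connected surface to its remaining boundary components produces $Z_n$, for any large $n$. This gives the embedding. $\square$

### 3.3 Killing the Fundamental Group.

**Proof of Proposition 3.1:** A reservoir lies in a flat $\mathbb{CP}^1$-bundle over the union of $Z$ with some strips. Let $\Gamma$ consist of two copies of this surface. A completion $X_0$ then contains two disjoint reservoirs $K$ and $K'$.

A point over $\Gamma$ which is outside the reservoirs can be joined in its leaf to the region over $\hat\Gamma\setminus\Gamma$, through a free side of the strip or of $Z$. The holonomy over that region is dense. Hence $K$ is accessible in $X_0$, and $K'$ is accessible in $X_0\setminus K$.

Sum $X_0$ along its two distinguished loops with $X_{2,2}$ and with one further manifold from Proposition 2.1. Choose the latter so that the result $X_1$ has invariants $(\chi,\sigma)$. By Lemma 2.4, both accessibility properties persist.

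We claim that $\pi_1(X_1)$ is normally generated by finitely many disjoint hyperbolic loops in $X_1\setminus K$.

First consider $\pi_1(K')$. Let $e_1,e_2$ be standard generators of $\pi_1(Z)$. The classes $g_+$ and $g_+e_1$ are represented by disjoint hyperbolic loops over $\zeta=1000$. Likewise, $g_-$ and $g_-e_2$ are represented over $\zeta=-1000$. These four loops miss the networks of Lemma 3.2. Modulo these loops, the homotopy class of a lane in such a network is given by its word.

Put $d(\zeta)=e^{\alpha_1}\zeta$. For each handle $g$ of type (a) or (b), the word $g\circ d^n$ has an attracting fixed point when $n$ is large. Closed lanes with these words, and one with the word $d$, provide hyperbolic loops which kill the rest of $\pi_1(K')$.

Now base $\pi_1(X_1)$ at the entrance of $K'$, which is contractible. Any loop may be pushed off $K\cup K'$. Each of its points is joined to the entrance by a path in its leaf, and this path may be varied continuously over a neighbourhood of the point. Subdividing the loop expresses it as a product of leaf paths in $X_1\setminus(K\cup K')$ with both ends on the entrance.

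In a surface, paths between boundary points are products of simple arcs. So $\pi_1(X_1)$ is generated by finitely many simple arcs of this kind. After a small transverse displacement, they lie in distinct leaves.

Let $g$ be the holonomy of one of these arcs, defined on a small disc $P$. Close the arc by a lane in $K'$ whose word sends $g(P)$ into the interior of $P$. The resulting attracting fixed point gives a hyperbolic loop, which represents the arc modulo $\pi_1(K')$. All the lanes used form one network, so the loops are disjoint. This proves the claim.

Add parallel copies of one of these loops until there are $k$ in all, and apply Lemma 2.5 to each. We obtain $X\cong N_k\#k(S^1\times S^3)$ with $N_k$ simply connected. The reservoir $K$ is still accessible. It is a regular neighbourhood of a graph which is null-homotopic in $X$, so it lies in a ball. This proves (iii).

It suffices to check (ii) in $X_{2,2}$, since surfaces can be moved off loops. There, $a^2=6$, $a\cdot b=2$ and $b^2=0$. We show that $a$ and $b$ are independent modulo every prime in $H^2/\text{torsion}$. For odd primes, this holds because their Gram determinant is $-4$. The classes $a$ and $a+b$ have squares $6$ and $10$, so neither is even. If $b$ were even, then $a$ would be characteristic, giving $6\equiv2$ modulo $8$. This proves (ii).

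In particular, $N_k$ is not spin. Surgery on one more null-homotopic loop therefore adds $S^2\times S^2$, whichever framing is used. This proves (i). $\square$

## 4 - Preparing the Tori.

### 4.1 Introduction.

Throughout this section and the next, $X$ is a closed foliated manifold with an accessible reservoir $K$ in the interior of a ball $B$. We denote by $\Sigma\subset X\setminus B$ a finite disjoint union of tori with trivial normal bundles, on each of which $a$ and $b$ vanish.

In a box with holomorphic transverse coordinate $\zeta=y+iv$ and leaf coordinates $(z,x)$, a **tooth** is a rectangle
$$\Pi=\{v=h(y,z),\ x=0\},\qquad |y|\leq2,\quad z_0\leq z\leq z_1,$$
such that:

(i) $|h|<1/10$ and $|\partial_yh|<1/10$;

(ii) $\partial_zh>0$ outside a compact subset of $\{|y|<1,\ z_0<z<z_1\}$;

(iii) $h(1,z_*)=h(-1,z_*)=0$ for some $z_*\in(z_0,z_1)$.

Such a graph is transverse to the leaves exactly where $\partial_zh\neq0$.

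**Proposition 4.1**

*After an isotopy in $X\setminus B$, $\Sigma$ is transversal outside finitely many disjoint teeth. These are joined to disjoint arcs of the entrance by disjoint lanes, which meet $\Sigma\cup K$ only at their ends. The coordinate $\zeta$ of each tooth is an affine function of the coordinate of the entrance.*

The second part of this section confines the tangencies to boxes. The third joins these boxes to the entrance, and the fourth cuts out the teeth.

### 4.2 Confining the Tangencies.

**Lemma 4.2**

*After an isotopy in $X\setminus B$, $\Sigma$ is transversal outside finitely many disjoint boxes in $X\setminus B$. Each has smooth transverse coordinates $(y,v)\in[-1,1]^2$ and leaf coordinates $(z,x)\in[z_0,z_1]\times[-1,1]$. In each, $\Sigma$ is a graph $\{v=h(y,z),\ x=0\}$, with $|h|<1$ and with $\partial_zh>0$ near the boundary.*

**Proof:** We use Gromov's theorem on directed embeddings [12, 2.4.5]. It says that an embedded open manifold of positive codimension, whose tangent planes can be homotoped into a given open subset of the Grassmann bundle, can be isotoped so that they lie in that subset.

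Thicken $\Sigma$ to a hypersurface $Y=\Sigma\times(-1,1)$, with second coordinate $v$. Since $a$ vanishes on $\Sigma$, there is a nowhere zero leafwise vector field along $Y$. It is homotopic to the normal field of $Y$, because $S^3$ is $2$-connected. We may therefore suppose that $Y$ is transverse to the leaves. Near $Y$, the foliation is then the product of an interval, with coordinate $x$, and a flow on $Y$.

Write the generator of this flow as $\xi+c\,\partial_v$, with $\xi$ tangent to the first factor. We may assume that $\xi$ has finitely many zeros on $\Sigma$. We first remove those at which $c>0$.

On each torus, the indices of the zeros sum to $0$. The field $\partial_v$ defines a section of $N\mathcal F$ with the same zeros, whose indices are multiplied by the sign of $c$, up to an overall sign. Since $b$ vanishes on the torus, the zeros with $c>0$ have total index $0$.

Join these zeros by an embedded arc which avoids the others and has finitely many tangencies with $\xi$. Along this arc, $df(\xi)$ can be prescribed while $f$ is kept arbitrarily small. So, replacing $\Sigma$ by the graph of a small function $f$ which vanishes near the zeros, we may suppose that $c>0$ on a disc containing the arc. On this disc, tilting the direction $\partial_v$ changes $\xi$ by an arbitrary vector field. We may thus cancel the zeros.

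Now cover $\{c\geq0\}$ by finitely many charts $(y_i,z_i)$ of $\Sigma$ in which $\xi$ is a positive multiple of $\partial/\partial z_i$. Choose them so that the levels of $z_i$ are orthogonal to $\xi$ for one fixed metric. Take bump functions $\psi_i\geq0$ in these charts with $\sum\psi_i\,dz_i(\xi)>c$ everywhere.

Let $\phi$ be a $1$-periodic function with $|\phi|\leq1$, such that $\phi'=1$ outside a small neighbourhood of $\mathbb Z$. Put
$$f=\epsilon\sum_i\psi_i\,\phi\big((z_i-\theta_i)/\epsilon\big).\tag{4.1}$$
For generic constants $\theta_i$, the arcs $\{z_i\in\theta_i+\epsilon\mathbb Z\}$ are pairwise disjoint, since they lie on distinct leaves of one foliation of the union of the charts. Taking the neighbourhood of $\mathbb Z$ small enough, we confine the steep parts of $f$ to disjoint thin rectangles about these arcs.

Outside the rectangles,
$$df(\xi)-c=\sum\psi_i\,dz_i(\xi)-c+O(\epsilon)>0,$$
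so the graph of $f$ is transversal there. Inside a rectangle, $f$ and $\partial f/\partial y_i$ are $O(\epsilon)$. The flow segments crossing the rectangle at heights $|v|\leq v_0$, for a small fixed $v_0$, multiplied by an $x$-interval, form the required box. $\square$

### 4.3 Disjoint Lanes.

In each of these boxes, choose disjoint intervals $I_1<I_2$ in $(z_0,z_1)$. We call the four sets $(-1,1)^2\times I_j\times\{\pm1\}$ its **ports**.

**Lemma 4.3**

*Let $C\subset(-1,1)^2$ be compact. There are finitely many disjoint lanes from the ports to the entrance, otherwise disjoint from $\Sigma$, $K$ and the boxes, such that the interiors of the footprints of the lanes leaving each port cover $C$.*

**Proof:** The surface $\Sigma$ and the boxes meet each leaf in a locally finite family of disjoint points and rectangles. Removing these does not disconnect any leaf of $X\setminus K$. So each point of a port is joined to the entrance by a simple arc, and hence by a lane. Finitely many such lanes have the covering property, and we may take their ends to be disjoint.

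It remains to separate them. We work with their cores $P\times[0,1]$, since disjoint cores thicken to disjoint lanes. Footprints may be disconnected, so a disjoint union of lanes is again a lane. By induction, it suffices to replace a lane $L$ by finitely many disjoint lanes which avoid a given lane $L_0$, and whose footprints have interiors covering the footprint of $L$.

Thicken $L_0$ to coordinates $(p,s,r)\in O\times[0,1]\times[-1,1]$. Here $O$ is an open neighbourhood of its footprint, the core lies in $\{r=0\}$, and the entrance is at $s=1$. Choose a smooth proper function $g:O\to[0,\infty)$ vanishing on the footprint. The compact set
$$\Phi=\{r=0,\ g(p)\leq1+s\}$$
contains $L_0$ and widens towards the entrance.

By Sard's theorem, almost every parallel copy of an arc of $L$ is transverse to $\{r=0\}$. We may thus replace $L$ by finitely many disjoint parallel lanes with small footprints, each of which meets a neighbourhood of $\Phi$ in finitely many transverse crossings.

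Consider one of these lanes, with footprint $P$ and crossings numbered $1,\dots,n$ in order. Let $C_j\subset P$ be the set of points whose $j$-th crossing lies in $\Phi$. Let $P_j$ be a very small closed neighbourhood of $C_j\setminus\bigcup_{i<j}C_i$, and let $P_{n+1}$ be one of $P\setminus\bigcup_iC_i$.

Over each $P_j$, take a parallel copy of the lane. Order these copies so that, at the $j$-th crossing, the $j$-th copy has larger $s$ than all later ones. This is done by placing each copy to the left or to the right of all its successors. For $j\leq n$, stop the $j$-th copy just before its $j$-th crossing, which occurs at $s=s_j$, say. Continue it beside $L_0$ to the entrance, at distance $|r|=\eta s_j$, where $\eta$ is a small constant. The last copy keeps its original route.

Every crossing which survives lies outside $\Phi$ or very near its lateral boundary. So the new lanes miss $L_0$. A diverted copy starts in or very near $\Phi$, and is well inside $\Phi$ as soon as $s$ has increased slightly. It can therefore meet a surviving crossing only near its own turning point, and the ordering of the copies prevents this. Finally, of two copies diverted on the same side of $L_0$, the one which turns at the larger value of $s$ stays further from $L_0$. The new lanes are thus embedded and disjoint. $\square$

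### 4.4 Cutting Out the Teeth.

**Proof of Proposition 4.1:** Within a box of Lemma 4.2, we may replace $h$ by any function with values in $(-1,1)$ and the same germ along the boundary, since linear interpolation gives an isotopy.

Put $h_i=h(\cdot,z_i)$ for $i=0,1$. Choose a function $h_*(y)$ with $-1<h_*<h_1$ everywhere and $h_*>h_0$ near $y=\pm1$. Apply Lemma 4.3 with a set $C$ whose interior contains $\{h_*\leq v\leq h_0\}$ for every box.

For small $l>0$ and $r\geq0$, put
$$G_{2r}=\min\big(h_0,\max(h_*,1-rl)\big).$$
These functions descend from $h_0$ to a function less than $h_1$. Where $G_{2r}$ and $G_{2r+2}$ differ, both take values in the row $[1-(r+1)l,\,1-rl]$.

Choose a function $\psi(y)$ with values in $[0,1]$ such that the supports of $\psi$ and of $1-\psi$ are each a union of disjoint closed intervals of length at most $l$. Put
$$G_{2r+1}=G_{2r}+\psi\,(G_{2r+2}-G_{2r}).$$
The step from $G_n$ to $G_{n+1}$ takes place in finitely many rectangles of the $(y,v)$-plane, each the product of one of these intervals with a row. We enlarge them slightly and call them the **cells** of step $n$. Cells whose step numbers are congruent modulo $4$ are pairwise disjoint.

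Let the new function $h$ pass from $G_n$ to $G_{n+1}$ on successive disjoint $z$-intervals $J_n$, and then increase to $h_1$. Smooth it, add a small positive drift in $z$, compensated during the final increase, and match it to the old function near the boundary. Every tangency of the new graph now lies in the interior of the product of some $J_n$ with a cell of step $n$.

Assign the steps $n\equiv0,1$ modulo $4$ to the ports $I_1,I_2$ at $x=1$. Assign the steps $n\equiv2,3$ to the ports $I_1,I_2$ at $x=-1$. For small $l$, each cell lies in the footprint of a lane leaving its port. Over the cell, join $J_n\times\{0\}$ to that lane by a straight strip in the $(z,x)$-rectangle.

Two overlapping cells using the same side belong to steps $2r$ and $2r+1$. Their strips are disjoint, because $J_{2r}<J_{2r+1}$ and $I_1<I_2$. We thus obtain disjoint lanes from all the cells to the entrance. For small $l$, the far end of each contains the product of its footprint with an arc. We narrow the lanes to such products, choosing the arcs pairwise disjoint.

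Finally, cover $\{\partial_zh\leq0\}$ by very small squares in the $(y,z)$-plane, and add to $h$ a function of the form (4.1), with $z_i=z$ and $\sum\psi_i>-\partial_zh$. Choose the constants so that the steep parts occupy pairwise disjoint $z$-intervals.

Over one such interval, the tangencies lie over the $y$-range of a single square. For small $\epsilon$, the curves $h(\cdot,z)$ are $C^1$-close there to one curve, which is nearly straight at the scale of that square. Transport the holomorphic coordinate of the entrance back along the lane. After an affine change of this coordinate, we therefore have a tooth. Teeth in the same cell occupy disjoint $z$-intervals, so they may use parallel strips of its lane. $\square$

## 5 - Making the Tori Transverse.

### 5.1 Introduction.

With $X$, $K$, $B$ and $\Sigma$ as in Section 4, we prove:

**Proposition 5.1**

*There is a foliation of $X$, equal to the given one outside $B$, for which $\Sigma$ is isotopic to a transversal.*

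We put $\Sigma$ in the form given by Proposition 4.1, and perform five torus surgeries in a network for each tooth. By Lemma 3.2, these networks embed disjointly in $K$, so it suffices to describe one of them.

The second part of this section describes the network and the first three surgeries. The third replaces the tooth by a transversal disc. The fourth describes the last two surgeries, and the fifth shows that the topology is unchanged.

### 5.2 The Network.

The **main box** is $D_{10}\times\{0\leq t\leq1/2,\ -3\leq s\leq1\}$. There is also an **auxiliary box**, two opposite sides of which are joined by a lane with holonomy $\zeta\mapsto e^{\alpha_1}\zeta$. This creates a hyperbolic loop $\beta$. We use primed coordinates (2.1) near $\beta$, normalised so that $\{\rho'\leq1\}$ lies in the network.

There are four further lanes.

The lane $L_1$ continues the lane of the tooth $\Pi$ from the entrance to the side $s=-3$. Its word approximates the affine map of Proposition 4.1. Conditions (i) and (ii) for a tooth are open, and (iii) is restored by a small leafwise change of $z$. So we may regard $\Pi$ as a tooth in the coordinates $(\zeta,t)$, with $t=z$. If the orientations require it, we use the mirror image of the network, which changes nothing below. Let $\Sigma_1$ be obtained from $\Sigma$ by pushing each tooth along its lane, as a finger ending at $\Pi\times\{s=-1\}$.

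The lane $L_2$ runs from the side $t=0$ to the side $t=1/2$, with footprint $P_\delta$ and holonomy $\delta$. On its way, it is contracted by an affine word, crosses the auxiliary box from $s'=-1$ to $s'=1$, and is expanded by the inverse word. It makes this crossing over a small disc not containing $w'=0$, in the region $\rho'<-1$.

The lanes $L_3$ and $L_4$ leave the side $s=1$. They end, respectively, on the side $s=-3$ and on the side $s'=-1$. Their footprints and words will be chosen in 5.4.

The main box and $L_2$ form part of the model (2.1), with $w$ and $\tau$ as in (3.1), where we now allow $w=\infty$ and $-3\leq s\leq1$. This part contains hyperbolic loops $\delta_\pm$ over $\zeta=\pm1$, and all points with $|\rho|$ large. Put $\lambda=m+\tau$, so that $(m,\lambda)$ is a basis of the lattice of $E$.

Using Lemma 2.2, with product framings and leaf discs of radius $1/4$, we perform surgery on:

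**(S1)** the Hopf torus of $\beta$ at $(\rho',s')=(0,0)$, along its meridian;

**(S2)** the Hopf torus of $\delta_+$ at $(\rho,s)=(R,0)$, along $\lambda$;

**(S3)** the Hopf torus of $\delta_-$ at $(\rho,s)=(-R,0)$, along $\lambda$.

Here $R$ is large. Let
$$\Delta_0=\{\rho'\leq0,\ t'=t_0,\ s'=-1/2\},$$
where $t_0$ is a value in the auxiliary box not used by $L_2$. In (S1), we choose the caps to lie on the same side of their boundaries as $\Delta_0$. The disc $\Delta_0$, the wall $\partial\Delta_0\times[-1/2,-1/4]$ and one cap then form a sphere $S_0$ with trivial normal bundle.

### 5.3 A Transversal Disc.

**Lemma 5.2**

*For large $R$, and a suitable choice of sides in (S2) and (S3), there is a transversal disc $\Delta$ which agrees with $\Pi\times\{0\}$ near its boundary. It consists of a planar surface in $\{s=0\}$ and one cap from each of (S2) and (S3). The field $\partial_s$ extends to a nowhere zero normal field along $\Delta$.*

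**Proof:** We work in $\{s=0\}$. The arcs $A^\pm$ are graphs over $-1\leq y\leq1$. By the definition of a tooth, $A^+$ lies above $h(\cdot,z_0)$, and $A^-$ lies below $h(\cdot,z_1)$. Omitting the points $\zeta=\pm1$, replace the part $|y|\leq1$ of $\Pi$ by three pieces.

(i) A graph $t=t_-(\zeta)$ over the region between $h(\cdot,z_0)$ and $A^+$. It agrees with $\Pi$ along the bottom and the sides, and $t_-\leq z_*$, with equality exactly on $A^+$.

(ii) A graph $t=t_+(\zeta)$ over the region between $A^-$ and $h(\cdot,z_1)$. It agrees with $\Pi$ along the top and the sides, and $t_+\geq z_*$, with equality exactly on $A^-$.

(iii) The wall which leaves $A^+\times\{z_*\}$ in the direction of decreasing $t$, passes through $L_2$, and arrives at $A^-\times\{z_*\}$ from the side of larger $t$.

The inequalities on $t_\pm$ show that the resulting surface $W$ is embedded. The first graph lies below $A^+$ and the second lies above $A^-=\delta(A^+)$. So $W$ becomes a transversal once the wall is tilted. It is a twice punctured disc.

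About either puncture, $\arg w$ runs from $-\pi/4$ to $2\pi+\pi/4$, and the two edges are identified by $\delta$. In the coordinate $u=\log w$, this identification is translation by $\lambda$. Each end of $W$ is thus an embedded graph in $E\times\mathbb R$, given by a function $\rho(u)$ on a half-cylinder of $\mathbb C/\mathbb Z\lambda$. This function tends to $\pm\infty$ at the puncture $\zeta=\pm1$.

The points of the half-cylinder over one point of $E$ differ by multiples of $m$. Since the graph is embedded, $\rho(u+m)-\rho(u)$ has constant sign. So, over each point of $E$, successive sheets of the end have increasing $|\rho|$.

Cut off each end along a distant geodesic parallel to $\lambda$. By the preceding paragraph, the leafwise rays leaving this circle in the direction of increasing $|\rho|$ miss the remaining part of $W$. They form a wall leading to the boundary of a cap of (S2) or (S3). Choose the sides of the caps so that they continue $W$, and attach them. This gives $\Delta$.

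Along the boundary of each cap, $\partial_s$ is tangent to $\mu$, and the direction of $\mu$ extends over the cap. $\square$

Define
$$S=(\Pi\times\{-1\})\cup(\partial\Pi\times[-1,0])\cup\Delta.$$
This is an embedded sphere. It has trivial normal bundle, since $\partial_s$ gives normal fields on $\Pi$ and on $\Delta$ which agree near the boundary.

Let $\Sigma_2$ be obtained from $\Sigma_1$ by replacing $\Pi\times\{-1\}$ with the rest of $S$, for every tooth. It consists of the transversal part of $\Sigma$, the walls of the fingers and the discs $\Delta$. It is therefore a transversal.

### 5.4 Two More Surgeries.

Let $\Pi'$ be the graph of $h+\epsilon$. The normal fields $\partial_v$ and $\partial_s$ are homotopic along $\Pi$. So, for small $\epsilon$, $S$ has a parallel copy
$$S'=(\Pi'\times\{-1\})\cup(\partial\Pi'\times[-1,0])\cup\Delta',$$
in which $\Delta'$ is a transversal.

In the pieces $D^2\times T^2$ inserted by (S2) and (S3), choose simple curves $\ell_+$ and $\ell_-$ of class $m+\mu$ in $T^2$. Choose them so that the solid tori $U_\pm=D^2\times\ell_\pm$ miss the caps used by $\Delta$ and $\Delta'$. The boundary of $U_\pm$ is a section of $E\times\partial D^2\to E$, and hence a transversal.

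Choose a small disc of $\partial U_\pm$ in the main box, about a point where $s=1/4$. This is possible because these points form a curve parallel to $\lambda$, along which $t$ takes every value modulo $1$. Push the disc to the side $s=1$, and then along $L_4$ or $L_3$, as follows.

The finger of $U_+$ follows $L_4$. We choose the word of $L_4$, and the shape of the small disc, so that the finger ends exactly at $\Delta_0$. Let $V_+$ be the union of $U_+$ with the solid finger, and put $T_+=\partial V_+\#S_0$. This torus consists of $\partial U_+$ minus a disc, a wall and a cap. It is therefore a transversal.

The finger of $U_-$ follows $L_3$. We arrange that it arrives at $s=-3$ with cross-section $[-3,3]\times[-1,1]$ in the $\zeta$-plane, at a constant value of $t$ just below $z_0$.

Extend $h+\epsilon$ to a function $h^+(y,t)$, defined for $|y|\leq3$ and for a slightly longer interval of $t$. We require that it run from $-1$ to $1$, and that $\partial_th^+>0$ outside the domain of $h$. Let $\Pi^+\supset\Pi'$ be its graph.

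Between $s=-3$ and $s=-2$, we deform the cross-section of the finger to $\Pi^+$. First tilt it to the graph of a function which increases with $t$ and exceeds $1/5$ before $t=z_0$. Then interpolate linearly to $h^+$. The boundary of the cross-section moves within leaves, and the cross-section never meets $\Pi$.

Continue the finger with cross-section $\Pi^+$ up to $s=-1$. Let $V_-$ be the union of $U_-$, this solid finger and $\overline{\Pi^+\setminus\Pi'}\times[-1,0]$. The annulus $\Pi^+\setminus\Pi'$ stays away from $\zeta=\pm1$, so it misses the regions of surgery. It also misses the wall (iii) of Lemma 5.2, since it lies below $A^+$ for $t<z_0$ and above $A^-$ for $t>z_1$.

Thus $V_-$ is a solid torus meeting $S'$ exactly in the disc $S'\setminus\operatorname{Int}\Delta'$. It is disjoint from $\Sigma_2$ and from the solid finger of $\Sigma_1$. It meets the collar $S^2\times[0,1]$ between $S$ and $S'$ only in $S'$.

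Put $T_-=\partial V_-\#S'$. This torus consists of $\partial U_-$ minus a disc, a wall, the annulus $(\Pi^+\setminus\Pi')\times\{0\}$ and $\Delta'$. It is therefore a transversal as well.

The transversals $T_+$, $T_-$ and $\Sigma_2$ are disjoint. Using Lemma 2.2, with framings as in Lemma 2.3(2), we perform surgery on:

**(S4)** $T_+$, along the longitude of $V_+$ parallel to $\ell_+$;

**(S5)** $T_-$, along the longitude of $V_-$ parallel to $\ell_-$.

Let $\tilde X$ be the foliated manifold obtained by doing all five surgeries for every tooth. It contains $\Sigma_2$ as a transversal. It also contains $X\setminus B$, and hence $\Sigma$.

### 5.5 The Topology of the Result.

By Lemma 2.3(2), (S4) amounts to surgery on the loop $\ell_+$ and on the sphere $S_0$. Likewise, (S5) amounts to surgery on $\ell_-$ and on $S'$.

**Lemma 5.3**

*$\Sigma_2$ is isotopic to $\Sigma$ in $\tilde X$.*

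**Proof:** After surgery on $S'$, the collar between $S$ and $S'$ is capped off to a $3$-ball bounded by $S$. The interior of this ball misses $\Sigma_1$. Pushing across it, for every tooth, takes $\Sigma_2$ to $\Sigma_1$. The solid fingers of $\Sigma_1$ miss all the regions of surgery, so they may then be retracted. $\square$

**Lemma 5.4**

*There is a diffeomorphism $\tilde X\to X$ which is the identity outside $B$.*

**Proof:** Close up $B$ to $S^4$ by adding a ball. By uniqueness of embedded balls, it suffices to show that the surgeries transform $S^4$ into $S^4$. We may treat one network at a time. We repeatedly use the fact that surgery on a generator of $\pi_1(S^1\times S^3)$ gives $S^4$, with either framing.

The torus of (S1) is the product of $S^1$ with an unknot, in a tube $S^1\times D^3$ about $\beta$. So (S1) replaces this tube by $S^1\times(D^3\#S^1\times S^2)$, and $S_0$ is a non-separating sphere in one slice. The complement of the tube in $S^4$ is $D^2\times S^2$. The result is therefore $T^2\times S^2$, with surgery performed on one circle factor.

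Surgery on $S_0$ turns $T^2\times S^2$ into $\#2(S^1\times S^3)$, and the surgery on the circle factor removes one summand. After (S1) and surgery on $S_0$, we thus have $S^1\times S^3$.

The lane $L_2$ crosses the solid torus bounded by the torus of (S1) exactly once. So $\delta_+$ meets the product of $S^1$ with a sphere parallel to $S_0$ exactly once, and it generates the fundamental group. By Lemma 2.3(3), (S2) again produces $S^1\times S^3$. Its first homology is generated by $\mu$, while $m$ bounds a disc. Hence $\ell_+$ is a generator, and surgery on it gives $S^4$.

It remains to perform (S3) and the surgeries on $\ell_-$ and $S'$. After surgery on $\ell_-$, the core torus of (S3) compresses to a sphere $G$ with trivial normal bundle. Here the two relevant framings of $\ell_-$ agree, since both come from the product structure of $D^2\times T^2$.

The sphere $S'$ contains exactly one cap of (S3), so it meets $G$ transversely in one point. A neighbourhood of $S'\cup G$ is thus a punctured $S^2\times S^2$, which surgery on either sphere turns into a ball. We may therefore perform surgery on $G$ instead of $S'$.

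By Lemma 2.3(1), the combined effect is then to remove a neighbourhood of the Hopf torus of $\delta_-$ and to fill it in so that $m+\mu$ bounds. In a tube about $\delta_-$, this is the product of $S^1$ with $\pm1$ Dehn surgery on an unknot in $D^3$. It does not change the manifold. $\square$

**Proof of Proposition 5.1:** Transport the foliation of $\tilde X$ to $X$ by the diffeomorphism of Lemma 5.4. This diffeomorphism fixes $\Sigma$, so the result follows from Lemma 5.3. $\square$

## 6 - Constructing the Foliation.

### 6.1 Introduction.

We now prove the results stated in the introduction, using two classical theorems ([19], [20], [15]).

**Theorem 6.1 [Wall, 1964]**

*Two closed, simply connected four-manifolds with isomorphic intersection forms become diffeomorphic after connected sum with enough copies of $S^2\times S^2$. If $N$ is closed and simply connected with indefinite form, then every automorphism of the form of $N\#(S^2\times S^2)$ is induced by a diffeomorphism.*

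**Theorem 6.2 [James, 1968]**

*Let $L$ be a unimodular lattice with $\min(b^+,b^-)\geq r+1$. An isometry between two primitive sublattices of rank $r$ extends to an isometry of $L$, provided that it and its inverse preserve characteristic vectors of $L$.*

The second part of this section proves Theorem 1.3, and the third proves Corollary 1.4.

### 6.2 The Main Theorem.

**Proof of Theorem 1.3:** Necessity is Proposition 2.1(1). Conversely, suppose that (1.1) holds. Then $(\chi,\sigma)$ is admissible.

Perform surgery on finitely many loops generating $\pi_1(M)$. The classes $a$ and $b$ extend over the trace of these surgeries. The difference between $a+b$ and $w_2$ on the trace is a combination of the classes dual to the cocores of the $2$-handles, so we may adjust the extension of $a$ to make it vanish.

Restricting to the other end, we obtain classes on a simply connected manifold. They have the same products as before, their sum is characteristic, and they vanish on the belt spheres.

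Next, perform surgery on two trivial loops so as to add two copies of the non-trivial $S^2$-bundle over $S^2$. Add the class dual to the fibre of the first copy to $a$, and that of the second to $b$. The preceding properties persist, and $(a,b)$ takes the values $(1,0)$ and $(0,1)$ on sections of the two bundles.

Finally, perform surgery on further trivial loops, each adding $S^2\times S^2$, until $k$ loops have been used. Call the result $N'_k$, and its classes $a'$ and $b'$.

By Lemma 2.3(3), $N'_k\#k(S^1\times S^3)$ is obtained from $M$ by surgeries on $k$ tori, one in a small neighbourhood of each loop. Let $\Sigma$ be the union of the core tori. Each of them lies in a copy of $(D^2\times S^2)\#(S^1\times S^3)$, whose second homology is generated by a belt sphere. So $a'$ and $b'$ vanish on each component of $\Sigma$.

Now let $X\cong N_k\#k(S^1\times S^3)$ be the foliated manifold of Proposition 3.1. The manifolds $N_k$ and $N_k'$ have odd forms of the same rank and signature. For large $k$, these forms are indefinite, and hence isomorphic. By Theorem 6.1, after increasing $k$, the two manifolds are diffeomorphic.

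On each side, the two classes span a primitive sublattice of rank $2$, and the two Gram matrices are equal. In either sublattice, a vector is characteristic exactly when both of its coefficients are odd. By Theorems 6.2 and 6.1, for large $k$ we may choose the diffeomorphism so that it identifies the two pairs of classes.

Thus $N_k'\#k(S^1\times S^3)$ has a foliation with Euler classes $a'$ and $b'$, and with an accessible reservoir inside a ball $B$. After an isotopy, $\Sigma$ misses $B$. By Proposition 5.1, we may change the foliation inside $B$ so that $\Sigma$ becomes isotopic to a transversal. A change inside a ball does not affect the Euler classes. Moving the foliation by this isotopy, we may assume that $\Sigma$ itself is a transversal.

By Lemma 2.2, the inverse surgeries along $\Sigma$ now give a foliation of $M$. Its Euler classes agree with $a$ and $b$ outside a neighbourhood of the $k$ loops. Restriction to the complement of such a neighbourhood is injective on $H^2(M;\mathbb Z)$, so they are equal to $a$ and $b$. $\square$

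### 6.3 The Existence Criterion.

**Proof of Corollary 1.4:** Condition (i) is necessary by Proposition 2.1. If the intersection form is definite or zero, then $b^2=0$ forces $b$ to be torsion, and so $\chi=a\cdot b=0$. Thus (ii) is necessary as well.

Conversely, assume (i) and (ii). Since $w_2(M)$ has an integral lift, every characteristic vector of the intersection form is represented by such a lift. It therefore suffices to solve (1.1) modulo torsion.

Suppose first that the form is indefinite. We find a characteristic vector $c$ and a vector $f$ such that
$$c^2=3\sigma+2\chi,\qquad f^2=0,\qquad c\cdot f=2.$$
If the form is odd, diagonalise it with first entries $+1$ and $-1$. Take $f=(1,1,0,\dots,0)$ and $c=(q+2,q,1,\dots,1)$, where $q=(\chi+\sigma)/2-1$ is odd. If the form is even, let $e,f$ span a hyperbolic summand, and take $c=2e+2nf$, where $8n=3\sigma+2\chi$. In both cases, $b=(\chi/2)f$ and $a=c-b$ solve (1.1).

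Otherwise, $\chi=0$, and the form is definite or zero, of rank $n=|\sigma|$ divisible by $4$. By Donaldson's theorem [6], a definite intersection form of a closed, oriented, smooth four-manifold is diagonalisable over $\mathbb Z$. Take $b=0$, and let $a$ have $n/4$ coordinates equal to $3$ and the others equal to $1$. Then $a$ is characteristic and $a^2=3\sigma$.

Finally, when $M$ is simply connected, $\chi\pm\sigma=2+2b^\pm$. Condition (i) then says that $b^+$ and $b^-$ are odd, and this implies (ii). $\square$
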